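\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{theorem}

\begin{document}

\title[Failure of semiprimitivity for group algebras]{Failure of semiprimitivity for prime finitely generated group algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{16S34 (primary), 16N20, 16D60, 20E08 (secondary)}
\keywords{Group algebras, Jacobson radical, semiprimitivity problem, primitive rings, extended centroid, Grigorchuk group, inverted orbits.}

\begin{abstract}
We construct a finitely generated group $G$ such that, for every field $k$ of positive characteristic, the group algebra $k[G]$ is prime and has nonzero Jacobson radical. This disproves Passman's conjecture on the radical of a modular group algebra.
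\end{abstract}
\maketitle

\section{Introduction}

A ring $R$ is \emph{semiprimitive} if its Jacobson radical $J(R)$ is zero. The radical always contains the sum $N(R)$ of the nilpotent ideals of $R$. For the algebra of a group $G$ over a field $k$ of characteristic $p>0$ this part of the radical is well understood: $N(k[G])\neq 0$ exactly when $G$ has a finite normal subgroup of order divisible by $p$ \cite{P1}. Passman conjectured that
$$J(k[G])=N(k[G])\qquad\text{whenever $G$ is finitely generated.}$$
The conjecture goes back to his paper \cite{P2} of 1974; see also \cite[Chapter 8]{P3} and the survey \cite{P5}. For arbitrary groups it takes the form $J(k[G])=N^*(k[G])$, where $N^*(R)$ consists of the $r\in R$ such that $rS$ is nilpotent for every finitely generated subring $S$ of $R$. It predicts in particular that a prime group algebra of a finitely generated group is semiprimitive.

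Work of Hampton, Passman and Zalesskii confirmed the conjecture for solvable groups and for various linear groups (see \cite{P3,P5}). It also holds whenever $k[G]$ is primitive, as happens for many groups with free subgroups \cite{F1,AD,Fl}. The ideal $N^*(k[G])$ is induced from a locally finite subgroup, and Passman \cite{P4} determined the radical for all locally finite groups. The conjecture was therefore the missing step in a description of $J(k[G])$ for every group.

Infinite finitely generated torsion groups are natural test cases. Simple modules and proper quotients of their modular group algebras have been studied by Passman and Temple \cite{PT}, Sidki \cite{S} and Bartholdi \cite{B}. We show that abelian extensions of one such group, the first Grigorchuk group $\Gamma$, refute the conjecture, and that they do so in any prescribed set of characteristics.

\begin{theorem}\label{thm:main}
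Let $\pi$ be a nonempty set of primes. There is a residually finite group $G$, generated by four elements, such that $k[G]$ is prime for every field $k$ and the following hold.
\begin{enumerate}
\item[(i)] If ${\rm char}(k)\in\pi$, then $J(k[G])$ is nonzero and locally nilpotent.
\item[(ii)] If ${\rm char}(k)\notin\pi$, then $k[G]$ is left and right primitive.
\end{enumerate}
\end{theorem}

In case (i) we find the radical exactly (Theorem \ref{thm:radical}), and along the way we prove that $k[\Gamma]$ is semiprimitive over every field (Proposition \ref{prop:grig}). When $\pi=\{p\}$, the group $G$ is a permutational wreath product of $\mathbb Z/p\mathbb Z$ with $\Gamma$. It is a torsion group, and Bartholdi and Erschler \cite{BE} showed that it has intermediate growth. Elements of order $p$ are essential to the construction, so we do not settle the semiprimitivity problem in characteristic zero or for groups without $p$-torsion.

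The proof has two ingredients. To bound the radical from above we follow Ara and Bell \cite{AB}. They showed that a countable dimensional prime algebra with algebraic extended centroid has a countable cofinal family of nonzero ideals, and they deduced primitivity when idempotents are plentiful. We obtain such a family from their lemma and use characters of an abelian normal subgroup in place of idempotents. Elements of order ${\rm char}(k)$ in this subgroup are the only obstacle to that argument. To bound the radical from below we show that these elements produce a locally nilpotent ideal. This rests on the sublinear growth of inverted orbits of $\Gamma$, which was discovered in \cite{BE} in the study of word growth.

Section 2 collects what we need about $\Gamma$ and its group algebra. In Section 3 we construct the groups and prove Theorem \ref{thm:main}. The disproof of the conjecture by itself uses only Lemmas \ref{lem:inverted}, \ref{lem:group} and \ref{lem:prime} and Proposition \ref{prop:nil}.

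\section{The Grigorchuk group and inverted orbits}

Throughout, $\omega(H)$ denotes the augmentation ideal of $k[H]$, and groups act on the left. If $Y$ is a set, $kY$ is the $k$-vector space with basis $\{e_y\colon y\in Y\}$.

Let $X$ be the Cantor space of infinite sequences of $0$'s and $1$'s. A \emph{cone} is a subset $vX$, where $v$ is a finite binary word. Given bijections $g_0,g_1$ of $X$, we write $(g_0,g_1)$ for the bijection $0x\mapsto 0g_0(x)$, $1x\mapsto 1g_1(x)$. The \emph{first Grigorchuk group} $\Gamma$ \cite{G} is generated by the map $a$ that changes the first term of a sequence and by the maps defined recursively by
$$b=(a,c),\qquad c=(a,d),\qquad d=(1,b).$$
We use the following standard facts, for which see \cite[Chapter VIII]{H}.
\begin{enumerate}
\item[(G1)] The group $\Gamma$ is an infinite $2$-group, and $\{1,b,c,d\}$ is a Klein four-group.
\item[(G2)] For every $n$, the action of $\Gamma$ on prefixes of length $n$ is a transitive action on $\{0,1\}^n$.
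\item[(G3)] There is a normal subgroup $K$ of finite index in $\Gamma$ such that, for every cone $U=vX$ and every $g\in K$, the map that sends $vx$ to $vg(x)$ and fixes $X\setminus U$ pointwise belongs to $\Gamma$.
\end{enumerate}
The maps in (G3) form a subgroup $K_U\cong K$ of $\Gamma$. Let $\rho=111\cdots$, a point fixed by $b$, $c$ and $d$, and let $Y=\Gamma\rho$. By (G2), $Y$ is dense in $X$. A nontrivial element of $\Gamma$ moves every point of some nonempty open set, so it moves infinitely many points of $Y$.

The first lemma is due to Bartholdi and Erschler \cite[Section 4]{BE}, who found the exact order of growth. Only a weak form is needed here, and we give their argument with simpler weights.

\begin{lem}\label{lem:inverted}
Let $S\subseteq\Gamma$ and $T\subseteq Y$ be finite and let $\varepsilon>0$. For all sufficiently large $n$ and all $g_1,\ldots,g_{n-1}\in S$ we have
$$|T\cup g_1T\cup g_1g_2T\cup\cdots\cup g_1\cdots g_{n-1}T|\le\varepsilon n.$$
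\end{lem}

\begin{proof}
The \emph{inverted orbit} of a word $w=s_1\cdots s_m$ in the letters $a,b,c,d$ is
$$O(w)=\{s_1\cdots s_i\rho\colon 0\le i\le m\}.$$
Give $a,b,c,d$ the weights $3,3,2,1$ respectively, let $\|w\|$ be the total weight of $w$, and put $\delta(n)=\max\{|O(w)|\colon \|w\|\le n\}$. We claim that $\delta(n)/n\to0$.

Replacing two adjacent letters from $\{b,c,d\}$ by their product, or deleting them if they are equal, does not increase the weight. It does not change $O(w)$ either, because these letters fix $\rho$. In estimating $\delta$ we may thus assume that no two such letters of $w$ are adjacent.

Using the rule $a(g_0,g_1)=(g_1,g_0)a$ to move the letters $a$ to the right, we write $w=(w_0,w_1)a^j$ with $j\in\{0,1\}$. Each letter $b$ of $w$ contributes $a$ to one of the words $w_0,w_1$ and $c$ to the other. Similarly each $c$ contributes $a$ and $d$, and each $d$ contributes a single $b$. These contributions have weights $5,4,3$, whereas $ab,ac,ad$ have weights $6,5,4$. In the word $aw$ every letter from $\{b,c,d\}$ is immediately preceded by $a$, so
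$$\|w_0\|+\|w_1\|\le\tfrac56(\|w\|+3).$$
A prefix of $w$ has the form $(w_0',w_1')a^{j'}$, where $w_i'$ is a prefix of $w_i$. Since $\rho=1\rho$ and $a\rho=0\rho$, this prefix sends $\rho$ to $0w_0'(\rho)$ or to $1w_1'(\rho)$. Hence
$$|O(w)|\le|O(w_0)|+|O(w_1)|.$$

Let $\ell=\limsup\delta(n)/n$, which is at most $1$. For each $\ell'>\ell$ there is a constant $C$ with $\delta(m)\le\ell'm+C$ for all $m\ge0$. The two displayed inequalities give $\delta(n)\le\frac56\ell'(n+3)+2C$, so $\ell\le\frac56\ell'$. Letting $\ell'$ decrease to $\ell$ we get $\ell=0$, as claimed.

Now let $t\in T$ and write $t=h\rho$. Fix words representing $h$, $h^{-1}$ and the elements of $S$, and form the concatenation
$$hh^{-1}g_1hh^{-1}g_2\cdots hh^{-1}g_{n-1}h$$
without cancelling. Its weight is at most $C_tn$, where $C_t$ does not depend on $n$ or on the $g_i$, and its inverted orbit contains $g_1\cdots g_it$ for $0\le i\le n-1$. The set in the statement therefore has at most $\sum_{t\in T}\delta(C_tn)=o(n)$ elements.
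\end{proof}

We turn to the algebra $k[\Gamma]$. The next lemma says that $k[K]$ is not local. Its proof uses the linear action of $\Gamma$ on sequences, which was studied in \cite{B} (to be read with its erratum). Sidki \cite{S} obtained a result of this kind for the Gupta--Sidki $3$-group.

\begin{lem}\label{lem:nonlocal}
Let $k$ be a field. There exist $\beta\in\omega(K)$, a $k[K]$-module $W$ and a nonzero $w\in W$ such that $\beta w=w$.
\end{lem}

\begin{proof}
It is enough to show that $\omega(K)\not\subseteq J(k[K])$. Indeed, some element $w$ of a simple module $W$ then satisfies $\omega(K)w\ne0$, and so $w\in W=\omega(K)w$. If ${\rm char}(k)\neq2$, then $\omega(K)$ contains the nonzero idempotent $(1-g)/2$, where $g\in K$ is an involution, and we are done.

Let ${\rm char}(k)=2$ and suppose that $\omega(K)\subseteq J(k[K])$. Put $k'=k(\zeta)$, where $1+\zeta+\zeta^2=0$. A simple $k'[\Gamma]$-module $V$ is finitely generated over $k[K]$, so $\omega(K)V\neq V$ by Nakayama's lemma. As $K$ is normal, $\omega(K)V$ is a $k'[\Gamma]$-submodule, and hence it is zero. Thus $V$ is a simple module for the finite $2$-group $\Gamma/K$, and so it is trivial. It follows that the radical of $k'[\Gamma]$ is its augmentation ideal. In particular the element
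$$\theta=a+b+\zeta c+\zeta^2d,$$
whose augmentation is $1$, is a unit. We obtain a contradiction by showing that $\theta$ does not act surjectively on $k'Y$.

A point $y\neq\rho$ of $Y$ has the form $1^m0x$. Exactly one of $b,c,d$ fixes it, and the other two send it to $\sigma(y)=1^m0a(x)$. Consequently
$$(b+\zeta c+\zeta^2d)e_y=\lambda_y(e_y+e_{\sigma(y)})\quad\text{with }\lambda_y\in\{1,\zeta,\zeta^2\},$$
while $(b+\zeta c+\zeta^2d)e_\rho=0$. Join each $y\in Y$ to $ay$ and, if $y\ne\rho$, to $\sigma(y)$. Both $a$ and $\sigma$ are involutions and $ay\neq\sigma(y)$. We thus get a connected graph in which $\rho$ has degree one and all other vertices have degree two. This graph is a ray $\rho=z_0,z_1,z_2,\ldots$. By the formulas above, $\theta e_{z_i}$ is a nonzero multiple of $e_{z_{i+1}}$ plus a linear combination of $e_{z_0},\ldots,e_{z_i}$. Considering the largest index occurring in a vector, we see that $e_{z_0}\notin\theta(k'Y)$.
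\end{proof}

In the following proof we remove the terms of an element of an ideal one at a time. This is an explicit version of the reduction step in \cite[Lemma 3.1]{AB}, and it is also akin to the familiar commutator argument for normal subgroups of branch groups.

\begin{prop}\label{prop:grig}
The algebra $k[\Gamma]$ is semiprimitive for every field $k$.
\end{prop}

\begin{proof}
Suppose not. After multiplying by a scalar and a group element, we find in $J(k[\Gamma])$ an element $\alpha=1+\sum_{i=1}^n\lambda_ih_i$ with $n\geq 1$, $\lambda_i\in k$ and $1\neq h_i\in\Gamma$. Each $h_i$ moves infinitely many points, so we can choose $x_1,\ldots,x_n\in X$ such that the $2n$ points $x_i$, $h_i^{-1}x_i$ are distinct. Take cones $U_i\ni x_i$ so small that the $2n$ sets $U_i$, $h_i^{-1}U_i$ are pairwise disjoint. The $2n$ subgroups $K_{U_i}$, $h_i^{-1}K_{U_i}h_i$ then generate their direct product, which we call $H$.

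Let $u_i\in K_{U_i}$ and put $v_i=h_i^{-1}u_ih_i$. The linear operators $D_i(r)=u_ir-rv_i$ on $k[\Gamma]$ commute with one another and preserve every ideal. Since $D_i(h_i)=0$, we have
$$\prod_{i=1}^n(u_i-v_i)=D_1\cdots D_n(1)=D_1\cdots D_n(\alpha)\in J(k[\Gamma])\cap k[H].$$
An element of $k[H]$ that is invertible in $k[\Gamma]$ is invertible in $k[H]$, so this intersection lies in $J(k[H])$. Apply the surjection
$$k[H]\to k[K_{U_1}\times\cdots\times K_{U_n}]\cong k[K]^{\otimes n}$$
that sends the remaining $n$ direct factors to $1$. The radical of $k[K]^{\otimes n}$ then contains $(u_1-1)\otimes\cdots\otimes(u_n-1)$ for all $u_1,\ldots,u_n\in K$. By linearity it contains $\beta^{\otimes n}$, with $\beta$ as in Lemma \ref{lem:nonlocal}. This is impossible, because $\beta^{\otimes n}$ fixes the nonzero vector $w^{\otimes n}$ of $W^{\otimes n}$.
\end{proof}

\section{Prime finitely generated group algebras}

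The cones $1^p0X$, with $p$ prime, are pairwise disjoint. For each prime $p$ we fix a nontrivial element $t_p\in K_{1^p0X}$ and a point $y_p\in Y$ moved by $t_p$. Then $y_p\in 1^p0X$, and $t_p$ fixes $y_q$ for all primes $q\neq p$. Given a set $\pi$ of primes, let
$$f=(e_{y_p})_{p\in\pi}\in\prod_{p\in\pi}\mathbb F_pY,$$
let $M$ be the $\mathbb Z[\Gamma]$-submodule generated by $f$, and define
$$G_\pi=M\rtimes\Gamma.$$
This group is generated by $a,b,c$ and $f$. We have $G_\emptyset=\Gamma$, and $G_{\{p\}}=\mathbb F_pY\rtimes\Gamma$ is the wreath product mentioned in the introduction. For a prime $p$ we let $M_p$ be the subgroup of elements of $M$ of order dividing $p$; it is normal in $G_\pi$. We write $M$ multiplicatively when it is regarded as a subgroup of $G_\pi$.

\begin{lem}\label{lem:group}
Let $\pi$ be a nonempty set of primes.
\begin{enumerate}
\item[(i)] If $1\ne h\in\Gamma$, then $\{uhu^{-1}h^{-1}\colon u\in M\}$ is infinite.
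\item[(ii)] If $B$ and $B'$ are finitely generated subgroups of $M$, then $B\cap gB'g^{-1}=1$ for some $g\in\Gamma$.
\item[(iii)] If $p\notin\pi$, then $M_p=1$. If $p\in\pi$, then $M_p$ is a nonzero submodule of the factor $\mathbb F_pY$, and $G_\pi/M_p\cong G_{\pi\setminus\{p\}}$.
\item[(iv)] The group $G_\pi$ is residually finite.
\end{enumerate}
\end{lem}

\begin{proof}
We use additive notation in $M$.

(i) The set in question is $(1-h)M$. For $p\in\pi$ the projection $M\to\mathbb F_pY$ is onto, because $\Gamma$ is transitive on $Y$. The image $(1-h)\mathbb F_pY$ of our set is infinite, since $h$ moves infinitely many points of $Y$.

(ii) There is a finite set $S\subseteq\Gamma$ such that $B$ and $B'$ lie in the $\mathbb Z$-span of $Sf$. Every coordinate of every element of $B$ or $B'$ is then supported in
$$Z=\{sy_p\colon s\in S,\ p\in\pi\}.$$
Let $Z_n$ be the set of prefixes of length $n$ of points of $Z$. Since $y_p$ begins with $1^n$ when $p\ge n$, we have $|Z_n|\le(n+1)|S|$. Choose $n$ with $|Z_n|^2<2^n$. By (G2), the average of $|Z_n\cap gZ_n|$ over the image of $\Gamma$ in ${\rm Sym}(\{0,1\}^n)$ is $|Z_n|^2/2^n<1$. Thus $Z\cap gZ=\emptyset$ for some $g\in\Gamma$, and then $B\cap gB'=0$.

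(iii) An element of $M$ is killed by $p$ if and only if its $q$-coordinate vanishes for all $q\in\pi\setminus\{p\}$. So $M_p=0$ for $p\notin\pi$, while for $p\in\pi$ the subgroup $M_p$ is the kernel of the surjection $G_\pi\to G_{\pi\setminus\{p\}}$ that forgets the $p$-coordinate. In the latter case $t_pf-f$ is a nonzero element of $M_p$.

(iv) Let $p\in\pi$ and $n\geq1$. Projecting to the $p$-coordinate and replacing each point of $Y$ by its prefix of length $n$ defines a homomorphism from $G_\pi$ to the finite group $\mathbb F_p\{0,1\}^n\rtimes{\rm Sym}(\{0,1\}^n)$. These homomorphisms separate the elements of $G_\pi$, because finitely many distinct sequences have distinct prefixes of some common length.
\end{proof}

Elements of the \emph{extended centroid} of a prime ring $R$ are represented by bimodule homomorphisms from nonzero ideals of $R$ to $R$. Two such maps represent the same element when they agree on a nonzero ideal. The next lemma could be deduced from general results on group algebras (see \cite{P3} and, for the centroid, \cite{F2}), but a direct proof is short.

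\begin{lem}\label{lem:prime}
Let $\pi$ be a nonempty set of primes, let $k$ be a field, and let $R=k[G_\pi]$. Then every nonzero ideal of $R$ has nonzero intersection with $k[M]$, the algebra $R$ is prime, and its extended centroid is $k$.
\end{lem}

\begin{proof}
Write $\alpha\in R$ as $\sum_{h\in\Gamma}\alpha_hh$ with $\alpha_h\in k[M]$. For $u\in M$ we have
\begin{equation}\label{eq:conj}
u\alpha u^{-1}-\alpha=\sum_{h\neq1}\alpha_h(uhu^{-1}h^{-1}-1)h.
\end{equation}
If $\alpha$ commutes with $M$ and $h\neq1$, then by Lemma \ref{lem:group}(i) the finite support of $\alpha_h$ is invariant under infinitely many translations, so $\alpha_h=0$. Thus the centralizer of $M$ in $R$ is $k[M]$.

Let $I$ be a nonzero ideal, and choose $0\neq\alpha\in I$ with as few nonzero coefficients $\alpha_h$ as possible. Multiplying on the right by an element of $\Gamma$, we may assume that $\alpha_1\ne0$. The element \eqref{eq:conj} lies in $I$ and has fewer nonzero coefficients, so it vanishes for every $u\in M$. Hence $\alpha\in I\cap k[M]$.

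Two nonzero ideals therefore contain nonzero elements $\alpha\in k[B]$ and $\alpha'\in k[B']$ respectively, where $B,B'\le M$ are finitely generated. By Lemma \ref{lem:group}(ii) we may conjugate $\alpha'$ and $B'$ so that $B\cap B'=1$. Then $k[BB']\cong k[B]\otimes k[B']$, and so $\alpha\alpha'\neq0$. This proves that $R$ is prime.

Finally, let $\phi\colon I\to R$ be a bimodule homomorphism defined on a nonzero ideal, and take $0\ne\alpha\in I\cap k[M]$. The element $\beta=\phi(\alpha)$ commutes with $M$, so $\alpha,\beta\in k[B]$ for some finitely generated $B\le M$. Choose $g$ with $B\cap gBg^{-1}=1$. Computing $\phi(\alpha g\alpha g^{-1})$ in two ways gives $\beta\cdot g\alpha g^{-1}=\alpha\cdot g\beta g^{-1}$, which says that $\beta\otimes\alpha=\alpha\otimes\beta$ in $k[B]\otimes k[B]$. Thus $\beta=\lambda\alpha$ for some $\lambda\in k$, and $\phi$ agrees with multiplication by $\lambda$ on $R\alpha R$.
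\end{proof}

We can now produce the ideal that contradicts the conjecture.

\begin{prop}\label{prop:nil}
Let $\pi$ be a set of primes and let $k$ be a field of characteristic $p\in\pi$. Then $\omega(M_p)k[G_\pi]$ is a nonzero locally nilpotent ideal of $k[G_\pi]$.
\end{prop}

\begin{proof}
Since $M_p$ is a nontrivial normal subgroup, $\omega(M_p)k[G_\pi]$ is a nonzero two-sided ideal. It is spanned by the elements $(u-1)g$ with $u\in M_p$ and $g\in G_\pi$. Fix finite sets $E\subseteq M_p$ and $F\subseteq G_\pi$. It suffices to find $n$ such that every product of $n$ elements $(u_i-1)g_i$, with $u_i\in E$ and $g_i\in F$, is zero.

Put $v_i=(g_1\cdots g_{i-1})u_i(g_1\cdots g_{i-1})^{-1}$. Then
\begin{equation}\label{eq:product}
(u_1-1)g_1\cdots(u_n-1)g_n=(v_1-1)\cdots(v_n-1)\,g_1\cdots g_n.
\end{equation}
The $v_i$ generate an elementary abelian $p$-group $P$, of rank $r$ say. We have
$$k[P]\cong k[x_1,\ldots,x_r]/(x_1^p,\ldots,x_r^p),$$
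with $\omega(P)$ corresponding to $(x_1,\ldots,x_r)$. Hence the product \eqref{eq:product} vanishes as soon as $n>(p-1)r$.

Regard $M_p$ as a submodule of $\mathbb F_pY$, and let $T\subseteq Y$ be a finite set containing the supports of the elements of $E$. As $M$ is abelian, an element $g\in G_\pi$ acts on $M_p$ through its image $\bar g\in\Gamma$. So $v_i$ is supported in $\bar g_1\cdots\bar g_{i-1}T$, and
$$r\le|T\cup\bar g_1T\cup\cdots\cup\bar g_1\cdots\bar g_{n-1}T|.$$
By Lemma \ref{lem:inverted} there is an $n$, depending only on $E$ and $F$, for which the right-hand side is always at most $n/p$. For this $n$ all the products \eqref{eq:product} are zero.
\end{proof}

The order of the factors in $\bar g_1\cdots\bar g_{i-1}T$ is what makes this work. Ordinary trajectories $\rho, s_1\rho, s_2s_1\rho,\ldots$ can visit a new point at every step, as they can in any infinite connected Schreier graph. The distinction disappears for the usual lamplighter group $(\mathbb Z/p\mathbb Z)\wr\mathbb Z$. If $u$ and $t$ are its standard generators, of order $p$ and of infinite order respectively, then $(u-1)t$ is not nilpotent.

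For the remaining characteristics we use the following result of Ara and Bell \cite[Lemma 3.1]{AB}. \emph{If $R$ is a prime $k$-algebra whose extended centroid is algebraic over $k$, and $V$ is a nonzero finite dimensional subspace of $R$, then the ideals $I$ with $I\cap V\ne0$ have a nonzero element in common.} From there we build a left ideal comaximal with all nonzero ideals, in the manner of Formanek \cite{F1}.

\begin{prop}\label{prop:primitive}
Let $\pi$ be a nonempty set of primes and let $k$ be a field with ${\rm char}(k)\notin\pi$. Then $k[G_\pi]$ is left and right primitive.
\end{prop}

\begin{proof}
Write $R=k[G_\pi]$ as the union of nonzero finite dimensional subspaces $V_n$, $n\geq1$. By Lemma \ref{lem:prime} and the result just quoted, the intersection $I_n$ of all ideals that meet $V_n$ nontrivially is nonzero. Every nonzero ideal of $R$ contains some $I_n$.

By Lemma \ref{lem:prime} we may choose finitely generated subgroups $B_n\le M$ and nonzero elements $\alpha_n\in I_n\cap k[B_n]$. Conjugating the pairs $(\alpha_n,B_n)$ one after another, we can arrange by Lemma \ref{lem:group}(ii) that $B_n\cap B_1\cdots B_{n-1}=1$ for all $n$. The subgroup $B$ generated by the $B_n$ is then their restricted direct product.

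Let $\bar k$ be an algebraic closure of $k$. By Lemma \ref{lem:group}(iii), the order of the torsion subgroup of $B_n$ is invertible in $k$. So $\bar k[B_n]$ is a finite product of Laurent polynomial rings over $\bar k$, and there is a $k$-algebra homomorphism $\chi_n\colon k[B_n]\to\bar k$ with $\chi_n(\alpha_n)\ne0$. The maps $\chi_n$ have a common extension to a homomorphism $\chi\colon k[B]\to\bar k$. Its image is a field, being a subalgebra of $\bar k$. Thus $\mathfrak m=\ker\chi$ is a maximal ideal of $k[B]$ containing none of the $\alpha_n$.

Since $R$ is free as a right $k[B]$-module, $R\mathfrak m$ is a proper left ideal. Let $L$ be a maximal left ideal containing it. For every $n$ we have
$$1\in\mathfrak m+k[B]\alpha_n\subseteq L+I_n.$$
So $L$ contains no $I_n$, and hence it contains no nonzero ideal of $R$. The simple module $R/L$ is therefore faithful. Inversion in $G_\pi$ induces an anti-automorphism of $R$, so $R$ is right primitive as well.
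\end{proof}

Together, the two bounds identify the radical.

\begin{theorem}\label{thm:radical}
Let $\pi$ be a set of primes and let $k$ be a field of characteristic $p\in\pi$. Then
$$J(k[G_\pi])=\omega(M_p)k[G_\pi]\neq0,\qquad\text{whereas}\qquad N(k[G_\pi])=N^*(k[G_\pi])=0.$$
\end{theorem}

\begin{proof}
The ideal $I=\omega(M_p)k[G_\pi]$ is nonzero and nil by Proposition \ref{prop:nil}, so it lies in the radical. By Lemma \ref{lem:group}(iii) we have $k[G_\pi]/I\cong k[G_{\pi\setminus\{p\}}]$. This algebra is primitive by Proposition \ref{prop:primitive} if $\pi\ne\{p\}$, and it is semiprimitive by Proposition \ref{prop:grig} if $\pi=\{p\}$. Hence $J(k[G_\pi])=I$.

By Lemma \ref{lem:prime}, $k[G_\pi]$ is prime, so it has no nonzero nilpotent right ideal and $N(k[G_\pi])=0$. The subring $S$ generated by $G_\pi$ is finitely generated and spans $k[G_\pi]$ over $k$. If $rS$ is nilpotent then so is $rk[G_\pi]$, and therefore $r=0$. Thus $N^*(k[G_\pi])=0$.
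\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $G=G_\pi$, which is generated by $a,b,c,f$. It is residually finite by Lemma \ref{lem:group}(iv), and $k[G]$ is prime by Lemma \ref{lem:prime}. Part (i) follows from Theorem \ref{thm:radical} and Proposition \ref{prop:nil}, and part (ii) is Proposition \ref{prop:primitive}.
\end{proof}

Taking $\pi$ to be the set of all primes, we get one group that serves for all modular fields.

\begin{cor}
There is a finitely generated residually finite group $G$ such that $k[G]$ is prime for every field $k$, but is semiprimitive only when $k$ has characteristic zero.
\end{cor}

Our last result shows that the phenomenon is not tied to the Grigorchuk group. It is forced by subexponential growth whenever a suitable normal subgroup is present.

\begin{prop}
Let $G$ be a finitely generated group of subexponential growth, let $A$ be an elementary abelian normal $p$-subgroup of $G$, and let $k$ be a field of characteristic $p$. Then $\omega(A)k[G]$ is locally nilpotent.
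\end{prop}

\begin{proof}
Otherwise there are finite sets $E\subseteq A$ and $F\subseteq G$ such that, for every $n$, some product \eqref{eq:product} with $u_i\in E$ and $g_i\in F$ is nonzero. As in the proof of Proposition \ref{prop:nil}, the corresponding elements $v_1,\ldots,v_n$ generate a group of rank $r\geq n/(p-1)$. Some $r$ of them are linearly independent, so the products
$$u_1^{j_1}g_1\cdots u_n^{j_n}g_n=v_1^{j_1}\cdots v_n^{j_n}\,g_1\cdots g_n,\qquad j_1,\ldots,j_n\in\{0,1\},$$
take at least $2^{n/(p-1)}$ distinct values. All of them have word length at most $Cn$, for a constant $C$ independent of $n$. Hence $G$ has exponential growth, contrary to hypothesis.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} C. R. Abbott and F. Dahmani, Property $P_{naive}$ for acylindrically hyperbolic groups, \emph{Math. Z.} {\bf 291} (2019), 555--568.

\bibitem{AB} P. Ara and J. P. Bell, Primitivity of prime countable-dimensional regular algebras, \emph{Proc. Amer. Math. Soc.} {\bf 143} (2015), 2759--2766.

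\bibitem{B} L. Bartholdi, Branch rings, thinned rings, tree enveloping rings, \emph{Israel J. Math.} {\bf 154} (2006), 93--139; erratum, \emph{Israel J. Math.} {\bf 193} (2013), 507--508.

\bibitem{BE} L. Bartholdi and A. Erschler, Growth of permutational extensions, \emph{Invent. Math.} {\bf 189} (2012), 431--455.

\bibitem{Fl} F. I. Flores, PHP decompositions and primitivity of group rings, arXiv:2609.14814.

\bibitem{F1} E. Formanek, Group rings of free products are primitive, \emph{J. Algebra} {\bf 26} (1973), 508--511.

\bibitem{F2} E. Formanek, Maximal quotient rings of group rings, \emph{Pacific J. Math.} {\bf 53} (1974), 109--116.

\bibitem{G} R. I. Grigorchuk, On Burnside's problem on periodic groups, \emph{Funct. Anal. Appl.} {\bf 14} (1980), 41--43.

\bibitem{H} P. de la Harpe, \emph{Topics in geometric group theory.} Chicago Lectures in Mathematics. University of Chicago Press, Chicago, IL, 2000.

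\bibitem{P1} D. S. Passman, Nil ideals in group rings, \emph{Michigan Math. J.} {\bf 9} (1962), 375--384.

\bibitem{P2} D. S. Passman, A new radical for group rings?, \emph{J. Algebra} {\bf 28} (1974), 556--572.

\bibitem{P3} D. S. Passman, \emph{The algebraic structure of group rings.} Wiley-Interscience, New York, 1977.

\bibitem{P4} D. S. Passman, The Jacobson radical of group rings of locally finite groups, \emph{Trans. Amer. Math. Soc.} {\bf 349} (1997), 4693--4751.

\bibitem{P5} D. S. Passman, Semiprimitivity of group algebras: past results and recent progress, in \emph{Trends in ring theory (Miskolc, 1996)}, CMS Conf. Proc. {\bf 22}, Amer. Math. Soc., Providence, RI, 1998, 127--157.

\bibitem{PT} D. S. Passman and W. V. Temple, Representations of the Gupta--Sidki group, \emph{Proc. Amer. Math. Soc.} {\bf 124} (1996), 1403--1410.

\bibitem{S} S. Sidki, A primitive ring associated to a Burnside $3$-group, \emph{J. London Math. Soc. (2)} {\bf 55} (1997), 55--64.

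\end{thebibliography}
\end{document}
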